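\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Nb}{\overline{\mathcal{N}}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title[The limit cycles of Kostlan's random vector fields]{The limit cycles of Kostlan's random vector fields: linear growth, law of large numbers, and lower deviations}
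\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a planar polynomial vector field of degree $n$ with independent Kostlan components has $(c_*+o(1))n$ limit cycles, in expectation and with high probability, for a constant $c_*>0$. This settles, for this ensemble, the average-case form of the counting problem in the second part of Hilbert's sixteenth problem. A deficit of order $n$ has probability exponentially small in $n$, and this order is optimal.

The proof averages over the angle by which the field is rotated; for the lower deviations, and hence the law of large numbers, it also uses the sprinkled decoupling scheme of Muirhead and Wigman. Along the way we obtain a sharp bound on the mean length of the limit cycles of the rotations of an arbitrary polynomial field.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Limit cycles in Kostlan's ensemble}

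Let $p_n$ and $q_n$ be independent copies of the \emph{Kostlan polynomial}
\[
\sum_{j+k\le n}\sqrt{\frac{n!}{j!\,k!\,(n-j-k)!}}\;a_{jk}\,x_1^jx_2^k ,\qquad x=(x_1,x_2)\in\R^2,
\]
where the $a_{jk}$ are independent standard Gaussians. \emph{Kostlan's vector field} is $X_n=(p_n,q_n)$. A \emph{limit cycle} of the system $\dot x=X_n(x)$ is a closed orbit that is isolated among closed orbits, and we write $\Nc_n$ for the number of limit cycles in the whole plane.

The second part of Hilbert's sixteenth problem asks how many limit cycles a field of degree $n$ can have, and Smale \cite{Sm} asked for a bound polynomial in $n$; see \cite{Il} for the history. There are examples with at least $cn^2\log n$ limit cycles \cite{CL}, and we know of no polynomial upper bound. For equilibria, on the other hand, both the worst case and the average are understood: there are at most $n^2$ isolated ones, and $X_n$ has $n$ in expectation \cite{SS}. The question addressed here is:

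\medskip
\emph{How many limit cycles does a typical polynomial vector field of large degree have?}
\medskip

Lundberg \cite{Lu} proved that $\E[\Nc_n]\ge cn$ for large $n$, leaving open whether this is the true order of growth. To our knowledge no polynomial upper bound on $\E[\Nc_n]$ was available. Our main result gives the asymptotic law.

\begin{theorem}[Limit cycles of Kostlan's vector field]\label{t:main}
Almost surely every closed orbit of $X_n$ is a hyperbolic limit cycle. There is a constant $c_*\in(0,\infty)$ such that, as $n\to\infty$:
\begin{enumerate}[i.]
\item {\bf Linear growth.} $\E[\Nc_n]=(c_*+o(1))\,n$.
\item {\bf Law of large numbers.} $\Nc_n/n\to c_*$ in $L^1$.
\end{enumerate}
\end{theorem}

In one direction the law of large numbers holds with a strong quantitative bound.

\begin{theorem}[Lower deviations]\label{t:dev}
For every $\eps>0$ there is $c>0$ such that, for all sufficiently large $n$,
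\[
\prob\big(\Nc_n<(c_*-\eps)n\big)\le e^{-cn}.
\]
\end{theorem}

Since the local scale of $X_n$ is $n^{-1/2}$, this is a bound of volume order. The order cannot be improved (Proposition \ref{p:opt}).

The constant $c_*$ is described by the \emph{Bargmann--Fock field}, the centred Gaussian field on $\R^2$ with covariance $e^{-|x-y|^2/2}$. Let $h_1,h_2$ be independent copies of it. For $\lambda\in(0,1]$ let $\mathfrak c(\lambda)$ be the mean number of limit cycles per unit area of the stationary vector field $(h_1,\lambda h_2)$; see \S\ref{s:dens}.

\begin{proposition}\label{p:const}
We have $\mathfrak c(\lambda)>0$ for every $\lambda\in(0,1]$, and $c_*=2\pi\int_0^1\mathfrak c(\lambda)\,d\lambda$.
\end{proposition}

\subsection{The Bargmann--Fock field and arbitrary polynomial fields}

For the field $(h_1,h_2)$ an asymptotic law was obtained in \cite{Lu} for the \emph{empty} limit cycles, those surrounding no other. We remove this restriction.

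\begin{theorem}[Limit cycles of the Bargmann--Fock vector field]\label{t:bf}
The number of limit cycles of $(h_1,h_2)$ contained in the disc $B_R$, divided by $\pi R^2$, converges almost surely and in $L^1$ to $\mathfrak c(1)\in(0,\infty)$ as $R\to\infty$.
\end{theorem}

The upper bounds behind these results come from a deterministic inequality. We identify $\R^2$ with $\C$, so that $e^{i\theta}X$ is the field $X$ with each vector turned through the angle $\theta$.

\begin{theorem}[Mean length of limit cycles]\label{t:length}
Let $X$ be any polynomial vector field of degree at most $n$, and let $L(\theta)$ be the total length of the limit cycles of $e^{i\theta}X$ contained in a given disc of radius $R$. Then
\[
\frac1\pi\int_0^\pi L(\theta)\,d\theta\le\pi nR .
\]
For odd $n$ the left-hand side can be made arbitrarily close to $\pi(n-1)R$.
\end{theorem}

In particular, the expected total length of the limit cycles in such a disc is at most $\pi nR$ whenever the two components are independent copies of a centred Gaussian polynomial of degree $n$, whatever its covariance.

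\subsection{Discussion}

\subsubsection{Random limit cycles}
Upper bounds on the expected number of limit cycles have been obtained near a centre, where the cycles are zeros of a single analytic displacement function. This is the setting of Brudnyi \cite{Br}, of part of \cite{Lu}, and of Krishnapur, Lundberg and Nguyen \cite{KLN}. Away from this perturbative regime there is no preferred transversal, and return maps degenerate near polycycles.

The problem resembles that of counting nodal components, for which Nazarov and Sodin proved a law of large numbers by passing to the local limit \cite{NS16}, and exponential concentration by counting components that survive small perturbations \cite{NS09}. We borrow both devices. The difference is that every nodal component encloses its own critical point, which gives an upper bound for free, whereas any number of nested limit cycles may surround one equilibrium.

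\subsubsection{Sprinkling and rotation}
Our scheme for the lower deviations (Theorem \ref{t:dev}) is the one used by Muirhead and Wigman \cite{MW} for the giant component of the excursion sets of Kostlan's ensemble. They work in a monotone family of sets indexed by the level. They approximate the ensemble by a field of finite range, and pay for the error by a small change of level (`sprinkling'). In a separate argument, for random spherical harmonics, they study the threshold level at which an event first occurs and control it by averaging over the symmetries of the ensemble.

A vector field has no level, but it does belong to a monotone family, namely its rotations $e^{i\theta}X$. This is Duff's classical theory of rotated vector fields \cite{Du}, see also \cite[\S4.6]{Pe}. The associated threshold is the angle at which a given point lies on a closed orbit, and functions of this kind have long been used to study particular systems, notably by Cherkas \cite{Ch}. For Gaussian fields the rotation is also a symmetry of the law. The step that we believe to be new is Proposition \ref{p:avg}, an averaged and quantitative form of the Bendixson--Dulac criterion, which turns these two facts into upper bounds.

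\subsection{Overview of the remainder of the paper}
Section \ref{s:prelim} collects facts about the ensemble and outlines the argument. Section \ref{s:angle} is deterministic; it develops the threshold angle and proves Theorem \ref{t:length}. In section \ref{s:apriori} we bound the number of cycles that the local limit does not see. Theorems \ref{t:main} and \ref{t:dev} are proved in section \ref{s:main}, and the remaining statements in section \ref{s:rest}.

\section{Preliminaries and outline of the proof}\label{s:prelim}

\subsection{Preliminaries}
We write $\jb x=(1+|x|^2)^{1/2}$, and $|\gamma|$ for the length of a curve $\gamma$. The letters $c,C$ denote positive constants that may change from line to line; in sections \ref{s:prelim}--\ref{s:apriori} they are absolute unless indicated. For a smooth field $Y$ we let $\phi=\arg Y$. Its gradient is well defined where $Y\ne0$, and $|\nabla\phi|\le|DY|/|Y|$.

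\subsubsection{The normalised field}
Multiplying a field by a positive function changes neither its orbits nor $\phi$. So we may replace $X_n$ by
\[
\X(x)=\jb x^{-n}X_n(x)=f_1(\Pi(x))+if_2(\Pi(x)),\qquad \Pi(x)=(1,x)/\jb x\in\Sc^2,
\]
where $f_1,f_2$ are independent copies of Kostlan's ensemble on the sphere, with covariance $(u\cdot v)^n$. Note that $e^{i\theta}\X$ has the law of $\X$.

Let $A_z=(D\Pi(z)^TD\Pi(z))^{1/2}$. Its eigenvalues are $\jb z^{-2}$ in the direction of $z$ and $\jb z^{-1}$ in the orthogonal direction. Since $|D^j\Pi(x)|\le C_j\jb x^{-j}$,
\begin{equation}\label{e:der}
\E\big[|D^j\X(x)|^s\big]^{1/s}\le C_{j,s}\big(\sqrt n/\jb x\big)^j,\qquad j\ge0,\ s\ge1 .
\end{equation}
The matrix $D\X(z)$ is independent of $\X(z)$ and equals $\sqrt n\,\G A_z$, where $\G$ is a $2\times2$ matrix of independent standard Gaussians. A planar Gaussian has negative moments of all orders less than $2$, so
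\begin{equation}\label{e:phase}
\E|\nabla\phi(x)|\le C\sqrt n/\jb x .
\end{equation}
The least singular value $\sigma_0$ of $\G$ satisfies $\prob(\sigma_0\le t)\le Ct$. Finally, the Kac--Rice formula \cite[Ch.~6]{AW} gives, for measurable $H\ge0$,
\begin{equation}\label{e:kr}
\E\sum_{z:\,\X(z)=0}H(z,\X)=\frac n{2\pi}\int_{\R^2}\E\big[\,|\det\G|\,H(z,\X)\,\big|\,\X(z)=0\big]\frac{dz}{\jb z^3}.
\end{equation}

\subsubsection{Local scaling limits}
Put $F=h_1+ih_2$ and
\[
F_{n,z}(x)=\X(z+x/\sqrt n),\qquad F_z(x)=F(A_zx).
\]
If $z_n\to z$, the covariance of $F_{n,z_n}$ converges to that of $F_z$ locally uniformly with all derivatives. Hence $F_{n,z_n}\to F_z$ in law in $C^2_{loc}$. The field $F_z$ is stationary, its law is invariant under multiplication by $e^{i\theta}$, and its zeros are almost surely non-degenerate by Bulinskaya's lemma \cite[Ch.~6]{AW}.

\subsubsection{Finite-range approximation}
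We use the following result, proved by truncating each monomial away from the point where it concentrates.

\begin{proposition}[{\cite[Proposition 3.5]{MW}}]\label{p:fra}
Let $\mathcal U$ be a compact subset of $\{u\in\Sc^2:u_0,u_1,u_2>0\}$. There are $c_1,c_2>0$ with the following property. For $n\ge1$ and $r\ge n^{-1/2}$, the field $f_1$ can be coupled with a smooth Gaussian field $f_1^{(r)}$, whose values at spherical distance at least $r$ are uncorrelated, so that the centred Gaussian field $e=f_1-f_1^{(r)}$ satisfies, for $u,v\in\mathcal U$,
\[
|\E[e(u)e(v)]|\le c_1e^{-c_2n\max\{r^2,\,d_{\Sc^2}(u,v)^2\}},\qquad \E|\nabla e(u)|^2\le c_1ne^{-c_2nr^2}.
\]
\end{proposition}

\subsection{Outline of the proof}
The argument has four steps.

\begin{enumerate}[1.]
\item \textbf{The threshold angle.} A point $x$ lies on a closed orbit of $e^{i\theta}\X$ for at most one angle $\theta=\Theta(x)$. By rotation invariance and the coarea formula, the expected length of the limit cycles is an integral of $|\nabla\Theta|$. Although $\Theta$ is not a local function of the field, its gradient solves a Riccati equation along each cycle. As a periodic solution cannot blow up, the gradient admits local bounds.

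\item \textbf{Discarding atypical cycles.} With suitable weights, these bounds show that few cycles are much longer or much shorter than the local scale, and that few lie near infinity.

\item \textbf{Passing to the local limit.} The density of the remaining cycles is the expectation of an almost surely continuous functional of $F_{n,z}$. This gives the asymptotics of the mean.

\item \textbf{Sprinkled decoupling.} A hyperbolic cycle is trapped between closed orbits of the fields $e^{\pm i\delta}\X$, and this trap survives a small uniform error. We may therefore count traps in the finite-range approximation, which gives Theorem \ref{t:dev}. Together with Step 3, it also gives the law of large numbers.
\end{enumerate}

\subsection{Remarks}
Our upper bounds hold only after averaging over $\theta$. They say nothing about the largest possible number of limit cycles, and they give no rate for the upper deviations of $\Nc_n$. We do not compute the value of $c_*$.

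\section{The threshold angle}\label{s:angle}

In this section $Y$ is a smooth vector field on $\C$ or on the flat cylinder $\C/2\pi i\Z$. We set $\tau_\theta=e^{i\theta}Y/|Y|$ and parametrise orbits by arclength. As curves, the orbits of $e^{i\theta}Y$ depend only on $\theta\in\R/\pi\Z$.

\subsection{Definition and basic properties}
Let $U$ be the set of points lying on a closed orbit of $e^{i\theta}Y$ for some $\theta$. The first two parts of the next lemma go back to \cite{Du}.

\begin{lemma}\label{l:theta}
\begin{enumerate}[i.]
\item Each $x\in U$ lies on a closed orbit $\gamma_x$ of $e^{i\theta}Y$ for exactly one angle $\theta=\Theta(x)\in\R/\pi\Z$.
\item The set $U$ is open and $\Theta$ is smooth. The orbit $\gamma_x$ is hyperbolic if and only if $\nabla\Theta(x)\ne0$.
\item Along a hyperbolic closed orbit of $e^{i\theta}Y$ write $\nu=i\tau_\theta$ and $\nabla\Theta=\nu/w$. Then $w$ is finite and non-zero, and
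\begin{equation}\label{e:ode}
w'=1+bw,\qquad\text{where } b=\nu\cdot\nabla\phi=\dv\tau_\theta .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i). A closed orbit of $e^{i\theta}Y$ separates the surface. If $\theta'\ne\theta$ modulo $\pi$, then $e^{i\theta'}Y$ crosses it transversally and always in the same direction. So no closed orbit of $e^{i\theta'}Y$ can meet it.

(ii). Let $x\in U$, $\theta_0=\Theta(x)$ and $L=|\gamma_x|$. To first order, the normal displacement $y$ from $\gamma_x$ of a nearby orbit of $\tau_\theta$ satisfies $y'=by+(\theta-\theta_0)$. The return map $P(y,\theta)$ on a short normal segment at $x$ therefore has
\begin{equation}\label{e:mel}
\partial_\theta P(0,\theta_0)=\int_0^L\exp\Big(\int_s^Lb\Big)ds>0 .
\end{equation}
By the implicit function theorem, the equation $P(y,\theta)=y$ defines $\theta$ as a smooth function of small $y$. The corresponding closed orbits fill a neighbourhood of $x$. At $x$ we have $\nu\cdot\nabla\Theta=(1-\partial_yP)/\partial_\theta P$, which vanishes exactly when $\gamma_x$ is not hyperbolic.

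(iii). Take a local lift of $\Theta$, and consider on $U$ the unit fields $\tau=e^{i(\phi+\Theta)}$ and $\nu=i\tau$. Since $\Theta$ is constant along $\tau$, we have $\nabla\Theta=\kappa\nu$ for a smooth function $\kappa$. The field $\kappa\tau=-i\nabla\Theta$ is divergence-free, and $\dv\tau=\nu\cdot\nabla(\phi+\Theta)=b+\kappa$. Hence $\kappa'=-\kappa(\kappa+b)$ along the orbit. This is \eqref{e:ode} for $w=1/\kappa$.
\end{proof}

By Sard's theorem, for almost every $\theta$ all closed orbits of $e^{i\theta}Y$ are hyperbolic. For a Borel family $\Fc$ of closed curves, let $\Fc_\theta$ be the set of closed orbits of $e^{i\theta}Y$ that belong to $\Fc$. Let $U_\Fc\subseteq U$ be the union of all these orbits, and put
\[
\Nb(\Fc)=\frac1\pi\int_0^\pi\#\Fc_\theta\,d\theta .
\]
The coarea formula for $\Theta$ states that, for measurable $h\ge0$,
\begin{equation}\label{e:coarea}
\int_0^\pi\sum_{\gamma\in\Fc_\theta}\oint_\gamma h\,ds\,d\theta=\int_{U_\Fc}h\,|\nabla\Theta|\,dx .
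\end{equation}
Suppose now that $Y$ is random and that $e^{i\theta}Y$ has the law of $Y$ for all $\theta$. By Fubini's theorem, almost surely all closed orbits of $Y$ are hyperbolic, and
\begin{equation}\label{e:inv}
\E[\#\Fc_0]=\E[\Nb(\Fc)].
\end{equation}
In particular the first assertion of Theorem \ref{t:main} holds.

\subsection{Bounds on the threshold angle}

\begin{proposition}[Averaged Dulac inequality]\label{p:avg}
Let $g\ge0$ be $C^1$ on $\{Y\ne0\}$. Then
\begin{equation}\label{e:dulac}
\int_0^\pi\sum_{\gamma\in\Fc_\theta}\oint_\gamma g\,ds\,d\theta\le\int_{U_\Fc}\big|\dv(g\tau_\theta)(x)\big|_{\theta=\Theta(x)}\,dx\le\int_{U_\Fc}\big(|\nabla g|+g|\nabla\phi|\big)\,dx .
\end{equation}
\end{proposition}

\begin{proof}
On a hyperbolic closed orbit $\gamma$ of $e^{i\theta}Y$, equation \eqref{e:ode} gives
\[
(gw)'=g+w(g'+gb)=g+w\dv(g\tau_\theta).
\]
The left-hand side integrates to zero around $\gamma$, and $|w|=1/|\nabla\Theta|$. Therefore
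\[
\oint_\gamma g\,ds\le\oint_\gamma\frac{|\dv(g\tau_\theta)|}{|\nabla\Theta|}\,ds .
\]
Sum over $\gamma\in\Fc_\theta$, integrate over the regular values $\theta$, and apply \eqref{e:coarea}. The second inequality follows from $\dv(g\tau_\theta)=g'+gb$.
\end{proof}

\begin{lemma}[Pointwise bound]\label{l:point}
For $x\in U$ we have $|\nabla\Theta(x)|\le4+8M/|Y(x)|$, where $M=\sup_{B_1(x)}|DY|$.
\end{lemma}

\begin{proof}
We may assume that $\nabla\Theta(x)\ne0$. Let $\ell=\min\{1,|Y(x)|/(2M)\}$, so that $|\nabla\phi|\le1/\ell$ on $B_\ell(x)$. By \eqref{e:ode}, $w'\ge3/4$ at every point of $\gamma_x\cap B_\ell(x)$ where $|w|\le\ell/4$. Suppose that $|w(x)|\le\ell/4$, and follow the orbit backwards if $w(x)>0$ and forwards otherwise. Then $w$ reaches zero within arclength $\ell/3$, which is impossible. So $|\nabla\Theta(x)|\le4/\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:length}]
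On a line along which $X$ does not vanish identically, $\operatorname{Im}(e^{-i\beta}X)$ has at most $n$ zeros, for all but at most one $\beta\in[0,\pi)$. The variation of $\phi$ along the line, away from the zeros of $X$, is thus at most $\pi n$. For a disc $B$ of radius $R$ and a unit vector $e$, it follows that $\int_B|e\cdot\nabla\phi|\le2\pi nR$. Averaging over $e$ gives
\begin{equation}\label{e:crofton}
\int_B|\nabla\phi|\,dx\le\pi^2nR .
\end{equation}
Now apply \eqref{e:dulac} with $g=1$ to the curves contained in $B$.

For the last assertion take $n=2m+1$ and $X(x)=x(|x|^2-r^2+i\delta)^m$, with $r<R$. Every circle about the origin is a closed orbit for some angle. As $\delta\to0$, this angle varies by $\pi m-o(1)$ over radii $r+o(1)$. The mean length in $B_R$ is therefore at least $2\pi rm-o(1)$.
\end{proof}

\subsection{Stability}\label{s:dens}
Let $Y$ be a field on $\C$ and let $G:(0,\infty)\to[0,1]$ be measurable. Define
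\[
\mu_Y^G=\sum_\gamma\frac{G(|\gamma|)}{|\gamma|}\,ds|_\gamma ,\qquad
\Phi_G(Y)=\mathbf 1_{\{0\in U\}}\frac{G(|\gamma_0|)\,|\nabla\Theta(0)|}{\pi|\gamma_0|},
\]
where the sum is over the limit cycles of $Y$. Thus $\mu_Y^G$ spreads the mass $G(|\gamma|)$ evenly along $\gamma$. If the law of $Y$ is invariant under multiplication by $e^{i\theta}$, then \eqref{e:coarea} shows that
\begin{equation}\label{e:dens}
\E[\mu_Y^G](dx)=\E\big[\Phi_G(Y(x+\cdot))\big]\,dx .
\end{equation}
The number $\Nc(Y;D)$ of limit cycles contained in a domain $D$ satisfies
\begin{equation}\label{e:sand}
\mu_Y^{\mathbf 1_{(0,\ell]}}\big(\{x:B_\ell(x)\subseteq D\}\big)\le\Nc(Y;D)\le\mu_Y^1(D),\qquad\ell>0 .
\end{equation}
So for a stationary field the ratio $\E[\Nc(Y;D)]/\operatorname{Area}(D)$ has a limit in $[0,\infty]$ along the dilations of any bounded open convex set, and the limit does not depend on the set. This is what we call the mean number of limit cycles per unit area. For $F_z$ it equals
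\[
c(z):=\E[\Phi_1(F_z)] .
\]

\begin{lemma}[Stability]\label{l:stab}
Suppose that all zeros of $Y$ are non-degenerate. Let $S$ be the union, over all $\theta$, of the orbits of $e^{i\theta}Y$ that join two saddles (possibly equal).
\begin{enumerate}[i.]
\item The set $S$ has zero area.
\item Suppose that $Y(0)\ne0$ and $0\notin S$, and let $G$ be continuous with compact support. If $Y_k\to Y$ in $C^2_{loc}$, then $\Phi_G(Y_k)\to\Phi_G(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). The saddles form a countable set that does not depend on $\theta$. Suppose that a connection $x(t)$ occurs at the angle $\theta_0$. The derivative in $\theta$ of the gap between the two separatrices, measured on a transversal, is a non-zero multiple of the Melnikov integral
\[
\int_{-\infty}^\infty|Y(x(t))|^2\exp\Big(-\int_0^t\dv(e^{i\theta_0}Y)(x(t'))\,dt'\Big)dt>0 ;
\]
see \cite[\S4.6 and \S4.9]{Pe}. So every connection is isolated in the family, and $S$ is a countable union of smooth curves.

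(ii). Suppose first that $0\in U$. The return maps of $Y_k$ converge in $C^1$ to that of $Y$. By \eqref{e:mel} and the implicit function theorem, the origin lies on a closed orbit of a rotation of $Y_k$ for all large $k$, and both its length and the gradient of the threshold angle converge.

Now suppose that $0\notin U$, but that $\Phi_G(Y_k)\ne0$ for infinitely many $k$. Along a subsequence, the origin lies on closed orbits of $e^{i\theta_k}Y_k$ with $\theta_k\to\theta$ and with lengths tending to some $L\in(0,\infty)$. If the forward orbit of the origin under $\tau_\theta$ existed up to arclength $L$ inclusive, it would be closed. So it converges to a zero $z$ of $Y$ within finite length.

We claim that $z$ is a saddle of $e^{i\theta}Y$. It is clearly not a hyperbolic source. It is not a hyperbolic sink, since then the orbit of $e^{i\theta_k}Y_k$ through the origin would also converge to an equilibrium for large $k$. If the linearisation at $z$ were a centre, then in a norm that it conserves the distance $r$ to $z$ would satisfy $|dr/ds|\le Cr$, and could not reach zero in finite length. This proves the claim. The same argument applies to the backward orbit, so $0\in S$, a contradiction.
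\end{proof}

\section{A priori bounds for Kostlan's vector field}\label{s:apriori}

For a closed curve $\gamma$ let $\rho(\gamma)=\min_{x\in\gamma}\jb x$. We call $\gamma$ \emph{global} if $\diam\gamma\ge\rho(\gamma)/10$, and \emph{local} otherwise.

\begin{proposition}\label{p:apriori}
Let $n\ge2$, $K,\rho_1\ge1$ and $\delta\in(0,1)$. The expected number of limit cycles $\gamma$ of $X_n$ is at most:
\begin{enumerate}[i.]
\item $C\sqrt n\log n$, for global cycles;
\item $Cn/K$, for local cycles with $\sqrt n|\gamma|\ge K\rho(\gamma)^{3/2}$;
\item $CKn/\sqrt{\rho_1}$, for local cycles with $\sqrt n|\gamma|<K\rho(\gamma)^{3/2}$ and $\rho(\gamma)\ge\rho_1$;
\item $C\delta^{1/24}n$, for local cycles with $\sqrt n|\gamma|\le\delta$.
\end{enumerate}
In particular, taking $K=\rho_1=1$, we have $\E[\Nc_n]\le Cn$.
\end{proposition}

A direct use of \eqref{e:dulac} bounds the contribution of each dyadic scale. To sum over the scales we need decay near infinity and near the equilibria, and this is supplied by two lemmas.

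\begin{lemma}[Cycles near infinity]\label{l:inf}
There is a constant $C_0$ such that the following holds for $R\ge C_0n^{300}$ and $\eta=R^{-1/50}$. Outside an event of probability $Cn^4\eta$, the family $\Fc$ of curves with $R\le\rho(\gamma)<2R$ satisfies $\Nb(\Fc)\le C\eta$.
\end{lemma}

Let $\Nb(z,r)$ denote $\Nb(\Fc)$ for the family of curves that surround $z$ and have $\max_{x\in\gamma}|x-z|\in(r/2,r]$.

\begin{lemma}[Cycles around an equilibrium]\label{l:zero}
Let $z\in\R^2$, $\rho=\jb z$ and $0<r\le\rho/4$. Put $a=\rho/\sqrt n$ and $t=r/a$. Then
\[
\E\big[\,|\det\G|\,\Nb(z,r)\,\big|\,\X(z)=0\big]\le C(t+\log2\rho)\min\{1,t\rho\}^{1/24}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:apriori} assuming Lemmas \ref{l:inf} and \ref{l:zero}]
By \eqref{e:inv} it is enough to bound $\E[\Nb(\Fc)]$ for each of the four families.

(i). Let $\Fc^R$ consist of the global curves with $R\le\rho(\gamma)<2R$, where $R\ge1$ is a power of two. Each has length at least $R/20$ inside $B_{3R}$. In \eqref{e:dulac} take $g\in[0,1]$ equal to one on $B_{3R}$ and supported in $B_{4R}$, with $|\nabla g|\le C/R$. This gives
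\[
\Nb(\Fc^R)\le C+\frac CR\int_{B_{4R}}|\nabla\phi|\,dx .
\]
The right-hand side has expectation at most $C\sqrt n$ by \eqref{e:phase}, and is always at most $Cn$ by \eqref{e:crofton}. The first bound handles the $O(\log n)$ scales $R<C_0n^{300}$. For larger $R$, the second bound and Lemma \ref{l:inf} give $\E[\Nb(\Fc^R)]\le Cn^5R^{-1/50}$, and the sum of these terms is bounded.

(ii). Take $g(x)=\jb x^{-3/2}$. Each curve in the family has $\oint g\,ds\ge cK/\sqrt n$. By \eqref{e:phase}, the right-hand side of \eqref{e:dulac} has expectation at most $C\sqrt n\int\jb x^{-5/2}dx\le C\sqrt n$.

(iii) and (iv). Every closed orbit $\gamma$ surrounds a zero $z$. If $\gamma$ is local, then $\jb z/\rho(\gamma)\in[0.9,1.1]$, and $\gamma$ is counted in $\Nb(z,r)$ for some $r\in2^\Z$ with $r\le2\diam\gamma\le\min\{|\gamma|,\jb z/4\}$.

In case (iii) this forces $t\le CK\jb z^{1/2}$. The sum of the bounds in Lemma \ref{l:zero} over these dyadic values is at most $CK\jb z^{1/2}$. By \eqref{e:kr}, the expected number of cycles is at most
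\[
CKn\int_{\jb z\ge0.9\rho_1}\jb z^{-5/2}\,dz\le CKn/\sqrt{\rho_1}.
\]
In case (iv) we have $t\le\delta$. The sum is then at most $C(\delta\jb z)^{1/24}\log(2\jb z)$, and we conclude in the same way.
\end{proof}

\subsection{Cycles around an equilibrium}

\begin{proof}[Proof of Lemma \ref{l:zero}]
All probabilities and norms are conditional on $\X(z)=0$. The conditioned field is centred Gaussian with smaller covariance, so \eqref{e:der} remains valid.

\smallskip
\textbf{A bound at every scale.} The curves counted by $\Nb(z,r)$ lie in $B_r(z)$ and have length at least $r$. So \eqref{e:dulac} with $g=1$ gives
\[
\Nb(z,r)\le r^{-1}\int_{B_r(z)}|\nabla\phi|\,dx .
\]
For $x\in B_r(z)$, write $x-z=ay$, with $y_2$ the coordinate in the direction of $z$ and $y_1$ the orthogonal one. The angle $\omega$ between $\Pi(x)$ and $\Pi(z)$ satisfies
\[
n\sin^2\omega=\frac{na^2(\rho^2y_1^2+y_2^2)}{\jb x^2\rho^2}\ge c\,(y_1^2+y_2^2/\rho^2).
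\]
The two components of $\X(x)$ are independent, each of variance $1-\cos^{2n}\omega\ge c\min\{1,n\sin^2\omega\}$. By H\"older's inequality,
\[
\|\nabla\phi(x)\|_{L^{3/2}}\le\|D\X(x)\|_{L^9}\|1/\X(x)\|_{L^{9/5}}\le\frac Ca\Big(1+\frac1{|y_1|+|y_2|/\rho}\Big).
\]
Integrating over $|y|\le t$ yields
\begin{equation}\label{e:allscales}
\|\Nb(z,r)\|_{L^{3/2}}\le C(t+\log2\rho).
\end{equation}
Since $\det\G$ has all moments, this proves the lemma when $t\rho\ge1/4$.

\smallskip
\textbf{Small scales.} Let $s=t\rho<1/4$. Write $\sigma$ for the least singular value of $D\X(z)$, and $M$ for the supremum of $|D^2\X|$ over $B_{a/4}(z)$. Suppose that $Mr\le\sigma$. Then $|\X(x)|\ge\sigma|x-z|/2$ on $B_r(z)$, so every curve $\gamma$ counted by $\Nb(z,r)$ has $\oint_\gamma|\X|\,ds\ge c\sigma r^2$.

If $\gamma$ is a closed orbit of $e^{i\theta}\X$, then $\dv(e^{i\theta}\X)$ has integral zero over the interior of $\gamma$, and so vanishes at some point of $B_r(z)$. Hence $|\dv(e^{i\theta}\X)|\le CMr$ on all of $B_r(z)$. The first inequality in \eqref{e:dulac}, with $g=|\X|$, now gives
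\[
\Nb(z,r)\le\frac{CMr\cdot r^2}{\sigma r^2}=\frac{CMr}\sigma .
\]

We have $\sigma\ge\sqrt n\rho^{-2}\sigma_0$. By \eqref{e:der} and the Sobolev inequality, $M_0=a^2M$ has bounded moments. Thus $Mr/\sigma\le sM_0/\sigma_0$, and the event $E=\{M_0/\sigma_0>s^{-1/2}\}$ has probability at most $Cs^{1/4}$. Outside $E$ we have $\Nb(z,r)\le Cs^{1/2}$. On $E$ we use \eqref{e:allscales}:
\[
\E\big[|\det\G|\,\Nb(z,r)\mathbf 1_E\big]\le\|\det\G\|_{L^6}\|\Nb(z,r)\|_{L^{3/2}}\prob(E)^{1/6}\le Cs^{1/24}\log2\rho .\qedhere
\]
\end{proof}

\subsection{Cycles near infinity}

\begin{proof}[Proof of Lemma \ref{l:inf}]
Write $x=e^{u+iv}$. In the cylinder coordinate $u+iv$, the orbits of $e^{i\theta}X_n$ become those of $e^{i\theta}Z$, where
\[
Z(u,v)=e^{-nu-iv}X_n(e^{u+iv})=\sum_{j=0}^ne^{-ju}Z_j(v).
\]
Here $Z_j$ is a Gaussian trigonometric polynomial of degree at most $n+1$, with $\E|Z_j(v)|^2=2\binom nj$. In particular $\E\|Z_j\|_{C^2}\le Cn^{3+j/2}$. Let $H\subset\C$ be the convex hull of the range of $Z_0$. We claim that the following hold outside an event of probability $Cn^4\eta$:
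\begin{enumerate}[(a)]
\item $\|Z_0\|_{C^2}\le1/\eta$, and $|Z-Z_0|+|\nabla(Z-Z_0)|\le1/(\eta R)$ for $e^u\ge R/2$;
\item $X_n$ has no zero with $|x|\ge R/2$;
\item the origin is at distance at least $\eta$ from $\partial H$.
\end{enumerate}
Item (a) follows from Markov's inequality, and (b) from \eqref{e:kr}.

For (c), suppose first that $n$ is even. Then $Z_0(v+\pi)=-Z_0(v)$, so $H$ contains the parallelogram with vertices $\pm Z_0(0)$ and $\pm Z_0(\pi/2)$. These two vectors are independent standard Gaussians, so the parallelogram contains $B_\eta$ with probability at least $1-C\eta$. If $n$ is odd, we use that $Z_0$ is a circularly symmetric Gaussian process with covariance $2e^{-i(v-v')}\cos^n(v-v')$. Its constant Fourier coefficient is independent of the others, and has variance $2^{1-n}\binom n{(n+1)/2}\ge cn^{-1/2}$. Changing this coefficient translates $H$. The $\eta$-neighbourhood of the boundary of a planar convex set has standard Gaussian measure at most $C\eta$, so (c) fails with probability at most $Cn^{1/4}\eta$.

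Assume (a)--(c). A closed orbit in $\Fc$ lies in $\{|x|\ge R/2\}$ and surrounds a zero. By (b), it winds once around the cylinder.

\smallskip
\textbf{Case $0\in H$.} Then $B_\eta\subseteq H$. For each $\theta$ there are $v_\pm$ with $\pm\operatorname{Im}(e^{i\theta}Z_0(v_\pm))\ge\eta$. By (a), the half-line $\{v=v_+,\ e^u\ge R/2\}$ can be crossed only in the positive direction, and the corresponding half-line at $v_-$ only in the negative direction. No orbit can wind around the cylinder, and $\Nb(\Fc)=0$.

\smallskip
\textbf{Case $0\notin H$.} Now $\eta\le|Z_0|\le1/\eta$, and $\phi_0=\arg Z_0$ has a periodic branch with oscillation at most $\pi-2\eta^2$. Moreover $|\phi_0'|\le\eta^{-2}$ and $|\phi_0''|\le2\eta^{-4}$. On the interval of angles $\theta$ for which $\phi_0+\theta$ takes values in $(0,\pi)$, the integral $\int_0^{2\pi}\cot(\phi_0+\theta)\,dv$ decreases from $+\infty$ to $-\infty$. Let $\theta_0$ be its zero, and put $\psi=\phi_0+\theta_0$.

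We first show that
\begin{equation}\label{e:margin}
\sin\psi\ge c\eta^8 .
\end{equation}
Suppose that $m=\min\psi\le\eta^2$. Then $\psi\le\pi-\eta^2$, so $\cot\psi\ge-\eta^{-2}$ everywhere. Also $\psi\le2m$ on an interval of length $2\eta^2\sqrt m$. Hence
\[
0=\int_0^{2\pi}\cot\psi\,dv\ge c\eta^2m^{-1/2}-2\pi\eta^{-2},
\]
which gives $m\ge c\eta^8$. The same argument applies to $\pi-\max\psi$.

On $\{e^u\ge R/2\}$ the direction of $e^{i\theta}Z$ is $e^{i(\psi+\beta)}$, where $\beta=\theta-\theta_0+\arg(Z/Z_0)$. By (a),
\[
|\arg(Z/Z_0)|\le C\eta^{-2}/R,\qquad|\nabla\beta|\le C\eta^{-4}/R .
\]
By the choice of $\theta_0$, the function $I=u-\int_0^v\cot\psi$ is well defined on the cylinder. Its derivative along an orbit is $-\sin\beta/\sin\psi$, and on a closed orbit this must vanish somewhere. So if $\Fc_\theta$ is non-empty then, after changing $\theta$ by a multiple of $\pi$, we have $|\beta|\le C\eta^{-2}/R$ throughout $\{e^u\ge R/2\}$.

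In view of \eqref{e:margin}, each orbit in $\Fc_\theta$ is then a graph over $v$ of slope at most $C\eta^{-8}$. It meets $\{e^u<2R\}$, so $U_\Fc$ has area at most $C\eta^{-8}$ in the cylinder. Take $g=1/\sin\psi$. Then $g\tau_\theta=e^{i\beta}V$, where the field $V=\cot\psi(v)+i$ is divergence-free. Therefore
\[
|\dv(g\tau_\theta)|\le C\big(|\beta||DV|+|\nabla\beta||V|\big)\le C\eta^{-20}/R .
\]
Each orbit has $\oint g\,ds\ge2\pi$, so \eqref{e:dulac} gives $\Nb(\Fc)\le C\eta^{-28}/R\le C\eta$.
\end{proof}

\section{Proof of the main results}\label{s:main}

We prove Theorems \ref{t:main} and \ref{t:dev} with
\[
c_*=\int_{\R^2}c(z)\,dz .
\]
That $c_*>0$ is part of Proposition \ref{p:const}, which is proved independently in section \ref{s:rest}.

\subsection{The mean: Proof of Theorem \ref{t:main}(i)}
Let $G:(0,\infty)\to[0,1]$ be continuous with compact support. By Lemma \ref{l:point}, \eqref{e:der} and H\"older's inequality, $\Phi_G(F_{n,z})$ is bounded in $L^{3/2}$, uniformly in $n$ and $z$. By Lemma \ref{l:stab}(i) and stationarity, $F_z$ almost surely satisfies the hypotheses of Lemma \ref{l:stab}(ii). The convergence of $F_{n,z}$ in law therefore gives
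\[
\E[\Phi_G(F_{n,z})]\to\E[\Phi_G(F_z)].
\]
Rescaling \eqref{e:dens} and using dominated convergence, we obtain for every $R>0$
\begin{equation}\label{e:bulk}
\frac1n\E\sum_\gamma G(\sqrt n|\gamma|)\frac{|\gamma\cap B_R|}{|\gamma|}=\int_{B_R}\E[\Phi_G(F_{n,z})]\,dz\to\int_{B_R}\E[\Phi_G(F_z)]\,dz ,
\end{equation}
where the sum is over the limit cycles of $X_n$. Letting $G\uparrow1$ and $R\to\infty$ shows that $\liminf\E[\Nc_n]/n\ge c_*$. In particular $c_*<\infty$, by Proposition \ref{p:apriori}.

For the upper bound fix $\eps>0$. Choose first $K$, then $\rho_1$, then $\delta$, so that the bounds in Proposition \ref{p:apriori}(ii)--(iv) add up to at most $\eps n$. A limit cycle not covered by that proposition lies in $B_{2\rho_1}$ and satisfies $\delta<\sqrt n|\gamma|<K\rho_1^{3/2}$. Apply \eqref{e:bulk} with $R=2\rho_1$ and with $G=1$ on $[\delta,K\rho_1^{3/2}]$. This gives $\limsup\E[\Nc_n]/n\le c_*+\eps$. \qed

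\subsection{Sprinkled decoupling: Proof of Theorem \ref{t:dev}}
An \emph{$\eta$-trap} for a continuous field $Y$ is a closed annulus $A$ with smooth boundary such that $|Y|>\eta$ on $A$, and the inward normal component of $Y$ is either greater than $\eta$ on all of $\partial A$ or less than $-\eta$ on all of $\partial A$. Given integers $L,K\ge1$, let $\Tc_\eta(Y)$ be the largest number, not exceeding $K$, of disjoint $\eta$-traps in $(0,L)^2$. It has three properties.
\begin{enumerate}[(T1)]
\item It is lower semicontinuous in the uniform norm. If $|Y-Y'|\le\eta'$ on $[0,L]^2$, then $\Tc_\eta(Y')\ge\Tc_{\eta+\eta'}(Y)$.
\item A smooth field $Y$ has at least $\Tc_\eta(Y)$ closed orbits in $(0,L)^2$, by the Poincar\'e--Bendixson theorem.
\item As $\eta\downarrow0$ and $K\uparrow\infty$, the limit of $\Tc_\eta(Y)$ is at least the number of hyperbolic limit cycles of $Y$ in $(0,L)^2$.
\end{enumerate}
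For (T3), note that $\nabla\Theta\ne0$ on a hyperbolic cycle. For small $\delta$, the fields $e^{\pm i\delta}Y$ thus have closed orbits close to it, one on each side. The field $Y$ crosses these at the angles $\mp\delta$, so they bound a trap.

The law of the phase portrait is invariant under reflection in either axis. So it suffices to prove the following: for each compact $\Kc\subset(0,\infty)^2$ and each $\eps>0$, outside an event of probability $e^{-cn}$ the number of limit cycles in $(0,\infty)^2$ is at least $n(\int_\Kc c(z)\,dz-6\eps)$. From now on constants may depend on $\Kc$ and $\eps$.

\smallskip
\textbf{Local estimate.} By \eqref{e:sand}, Fatou's lemma, (T3) and monotone convergence, we can fix $L$, and then $K$ and $\eta$, such that
\[
L^{-2}\int_\Kc\E[\Tc_{3\eta}(F_z)]\,dz>\int_\Kc c(z)\,dz-\eps .
\]
Let $Q_1,\dots,Q_k$ be those squares $z_i+[0,L]^2/\sqrt n$, with $z_i\in(L/\sqrt n)\Z^2$, that meet $\Kc$. Thus $k\le Cn$. Put $F^i=F_{n,z_i}$. By local convergence, lower semicontinuity and Fatou's lemma, for large $n$,
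\begin{equation}\label{e:localmean}
\sum_{i\le k}\E[\Tc_{3\eta}(F^i)]\ge n\Big(\int_\Kc c(z)\,dz-2\eps\Big).
\end{equation}

\smallskip
\textbf{The approximation error.} Choose a compact neighbourhood of $\Kc$ in $(0,\infty)^2$, on which $\Pi$ is bi-Lipschitz. Apply Proposition \ref{p:fra} on its image, with $r=s/\sqrt n$, independently to $f_1$ and $f_2$. We obtain a field $\widetilde\X$ of finite range, with rescaled patches $\widetilde F^i$. Call $Q_i$ \emph{bad} if $\sup_{Q_i}|\X-\widetilde\X|>\eta$, and let $B$ be the number of bad squares.

\begin{claim}\label{c:bad}
If $s$ is a sufficiently large constant, then $\prob(B\ge\eps n/K)\le e^{-n}$ for all large $n$.
\end{claim}

\begin{proof}
We use the averaging argument from the proof of \cite[Proposition 3.12]{MW}. Let $m=\lceil\eps n/(4K)\rceil$. If $B\ge\eps n/K$, then one of the four fields $e=\pm\operatorname{Re}(\X-\widetilde\X)$, $\pm\operatorname{Im}(\X-\widetilde\X)$ exceeds $\eta/2$ in each square of some set $I$ of $m$ squares. Fix $e$ and $I$, and consider the Gaussian process
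\[
W=\frac1m\sum_{i\in I}e(x_i),\qquad (x_i)\in\prod_{i\in I}Q_i .
\]
The gradient bound in Proposition \ref{p:fra} and Dudley's entropy bound \cite[Theorem 1.3.3]{AT} give
\[
\E\sup W\le\max_i\E\sup_{Q_i}e\le Ce^{-cs^2}.
\]
At most $Cj^2$ squares lie within distance $j/\sqrt n$ of a given one, for $j\ge1$. So the covariance bound gives $\operatorname{Var}W\le Ce^{-cs^2}/m$. For large $s$, the Borell--TIS inequality \cite[Theorem 2.1.1]{AT} yields
\[
\prob(\sup W\ge\eta/2)\le\exp(-c\eta^2me^{cs^2}).
\]
There are at most $4\cdot2^k\le e^{Cn}$ choices of $e$ and $I$, and the claim follows on increasing $s$.
\end{proof}

\textbf{Conclusion.} The claim implies that $K\E[B]\le\eps n+1$ for large $n$. By (T1) and \eqref{e:localmean},
\[
\sum_{i\le k}\E[\Tc_{2\eta}(\widetilde F^i)]\ge n\Big(\int_\Kc c(z)\,dz-4\eps\Big).
\]
The variables $\Tc_{2\eta}(\widetilde F^i)$ take values in $[0,K]$. Since $\widetilde\X$ has finite range, they split into a bounded number of classes, each consisting of independent variables. By Hoeffding's inequality, their sum is within $\eps n$ of its mean outside an event of probability $e^{-cn}$. Finally, by (T1) and (T2), the number of closed orbits in $(0,\infty)^2$ is at least
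\[
\sum_{i\le k}\Tc_\eta(F^i)\ge\sum_{i\le k}\Tc_{2\eta}(\widetilde F^i)-KB .
\]
Almost surely these are all limit cycles, and Claim \ref{c:bad} completes the proof. \qed

\subsection{The law of large numbers: Proof of Theorem \ref{t:main}(ii)}
We have
\[
\E|\Nc_n/n-c_*|=\E[\Nc_n/n-c_*]+2\,\E\big[(c_*-\Nc_n/n)_+\big].
\]
The first term tends to zero by Theorem \ref{t:main}(i), and the second by Theorem \ref{t:dev}. \qed

\section{On the limiting density and the optimality of the deviation bound}\label{s:rest}

\subsection{The limiting density: Proofs of Proposition \ref{p:const} and Theorem \ref{t:bf}}

\begin{proof}[Proof of Proposition \ref{p:const}]
The change of variables $y=A_zx$ turns $\dot x=F_z(x)$ into $\dot y=A_zF(y)$. After a rotation of the axes and a change of time, this system has the law of $\dot y=(h_1,\jb z^{-1}h_2)$. Since $\det A_z=\jb z^{-3}$, we get $c(z)=\jb z^{-3}\mathfrak c(1/\jb z)$. Substituting $\lambda=1/\jb z$ in polar coordinates gives the formula for $c_*$.

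The spectral measure of the Bargmann--Fock field has full support. So, with positive probability, $F_z$ is uniformly close on a large disc to any given continuous field, and in particular to one that has a trap. The expected number of limit cycles in that disc is then positive, and $c(z)>0$ by \eqref{e:sand}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bf}]
We first check that $\mathfrak c(1)=\E[\Phi_1(F)]$ is finite. Cycles of length at least $1/4$ contribute a finite amount, by Lemma \ref{l:point}. A shorter cycle surrounds a zero $z$, and is counted in $\Nb(z,r)$ for some dyadic $r\le1/4$. The proof of Lemma \ref{l:zero} applies to $F$ with $a=\rho=1$: its derivatives have all moments, $DF(z)$ is a standard Gaussian matrix independent of $F(z)$, and given $F(z)=0$ each component of $F(x)$ has variance $1-e^{-|x-z|^2}$. By the Kac--Rice formula, the short cycles contribute at most $C\sum_rr^{1/24}<\infty$.

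The covariance of $F$ tends to zero, so $F$ is ergodic. The measures $\mu_F^G$ are thus stationary and ergodic, with finite intensity. Apply the multidimensional ergodic theorem to both sides of \eqref{e:sand} with $D=B_R$, and let $\ell\to\infty$.
\end{proof}

\subsection{Optimality of the lower deviation bound}

\begin{proposition}\label{p:opt}
There is $C>0$ such that $\prob(\Nc_n=0)\ge e^{-Cn}$ for all even $n\ge2$.
\end{proposition}

\begin{proof}
By \cite[Proposition 7.1]{MW}, for even $n$ the probability that $f_1\le-1$ on all of $\Sc^2$ is at least $e^{-Cn}$. On this event $p_n<0$ everywhere. Then $x_1$ decreases strictly along every orbit, so no orbit is closed.
\end{proof}

\end{document}
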